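\documentclass[final]{siamltex}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{exmp}{Example}
\newenvironment{example}{\begin{exmp}\rm}{\end{exmp}}

\title{INVARIANT SUBSPACES FOR FUNCTIONS OF ANTILINEAR OPERATORS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The invariant subspace problem for antilinear Hilbert space operators is
solved in the negative, even when real subspaces are admitted. For the
operator $A$ constructed, the problem is decided for every analytic
function of $A$. Namely, $f(A)$ has a nontrivial invariant real subspace
exactly when the imaginary part of the associated biradial function keeps
its sign near the origin. It has a nontrivial invariant complex subspace
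exactly when it is complex linear. The construction also answers a question
of Halmos: a complex linear Hilbert space operator without invariant
subspaces can have a reducible square. A self-adjoint antilinear operator is
shown to be a norm limit of antilinear operators without invariant real
subspaces if and only if its spectrum is a disc.
\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{INVARIANT SUBSPACES}{FUNCTIONS OF ANTILINEAR OPERATORS}

\section{Introduction}
Function theory and the study of invariant subspaces have long developed
together. For antilinear operators, the appropriate function space was
identified by Huhtanen and Per\"am\"aki \cite{HP}, who also pointed to the
antilinear counterpart of the invariant subspace problem. Compact antilinear
operators have invariant subspaces \cite{Ru}, and so do self-adjoint ones.
The general problem comes in two forms, since an antilinear operator can be
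asked to preserve a complex subspace or merely a real one. The complex
linear problem was recently solved in the negative \cite{Cl}, and a
counterexample to the first form is readily extracted from this. The second
form does not yield to such reductions. In this paper it is solved, together
with the corresponding problems for all the functions of the operator
constructed.

To state the result, let $A$ be a bounded quasinilpotent antilinear operator
on a complex Hilbert space. If $f(z)=u(z^2)+v(z^2)z$ is analytic at the
origin, then $f(A)=u(A^2)+v(A^2)A$ is a real linear operator. The biradial
function attached to it in \cite{HP} is
\begin{equation}\label{hat}
\hat f(\lambda)=u(|\lambda|^2)+v(|\lambda|^2)\lambda .
\end{equation}
We construct an $A$ for which, whatever $f$ is,
\begin{equation}\label{crit}
\begin{array}{c}
f(A)\ \text{has no nontrivial closed invariant real subspace}\\[2pt]
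\Longleftrightarrow\quad \Im\hat f\ \text{changes sign at the origin.}
\end{array}
\end{equation}
In particular, the real span of $x,Ax,A^2x,\ldots$ is dense for every
$x\ne0$. On the other hand, every complex linear function of $A$ is
reducible. Such operators are found arbitrarily close to each self-adjoint
antilinear operator whose spectrum is a disc.

For complex linear operators, Halmos asked whether an operator without
invariant subspaces can have a square which has one \cite[p.~898]{Ha}. The
answer is yes. For every $q$ we construct a quasinilpotent Hilbert space
operator $T$ such that, for nonconstant $g$ analytic at the origin, $g(T)$
has a nontrivial invariant subspace exactly when
$$g(\omega z)\equiv g(z)\quad\text{for some }\omega\neq1
\text{ with }\omega^q=1.$$
The case $q=2$ gives \eqref{crit} after a change of the complex structure.

The starting point is the coupled-block construction of Claude \cite{Cl},
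which we follow in the form given in \cite{CCFH}. It has been carried out
over the reals in \cite{QQ}. We modify it by inserting a grading and
non-real multipliers. That a non-real phase can remove the invariant real
subspaces of a complex linear operator is noted in \cite{BCNV}. On $\ell^1$,
Troitsky \cite{Tr} used a parity grading of Read's operator to make its
square commute with a projection, and Gallardo-Guti\'errez and Read
\cite{GR} found an operator none of whose nonconstant analytic functions has
an invariant subspace. The new ingredients here are a normal form for
biradial functions and an interpolation argument which treats all analytic
germs at once, with bounds independent of the size of the blocks.

The paper is organized as follows. In Section \ref{sec2} the normal form is
derived and the main theorem is stated. Section \ref{sec3} contains the
graded construction, with full proofs. In Section \ref{sec4} the functions
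of the resulting operator are analyzed and the main theorem is proved.
Perturbations of self-adjoint antilinear operators are the subject of
Section \ref{sec5}.

\section{Functions of antilinear operators and invariant subspaces}
\label{sec2}
All operators are bounded and all subspaces are closed. A subspace is
nontrivial if it differs from $\{0\}$ and from the whole space. Conjugations
are denoted by $\tau$. An operator $B$ is quasinilpotent if
$\norm{B^n}^{1/n}\to0$.

\begin{definition}
A real linear operator on a complex Hilbert space is $\C$-transitive if it
has no nontrivial invariant complex subspace. It is $\R$-transitive if it
has no nontrivial invariant real subspace.
\end{definition}

The second property is considerably stronger.

\smallskip

\begin{example}
Let $Q$ be a $\C$-transitive quasinilpotent complex linear operator on
$\ell^2$ \cite{Cl,CCFH}. On $\ell^2\oplus\ell^2$ set
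$A_0(x,y)=(\tau y,\tau(iI+Q)x)$. Then $A_0^2=(iI+Q)\oplus\tau(iI+Q)\tau$,
and the summands have the spectra $\{i\}$ and $\{-i\}$. An invariant complex
subspace therefore splits into two trivial pieces, which $A_0$ interchanges.
Hence $A_0$ is $\C$-transitive. It is not $\R$-transitive, because the
imaginary axis separates the spectrum of its complexification.

Real matrices do not help either, since $M\tau$ preserves the real sequences
whenever $M$ is real. Moreover, the kernel of a nilpotent antilinear
operator on $\C^n$ has real dimension at least two, so the operator has no
real cyclic vector. The cyclic nilpotent blocks of \cite{Cl} thus have no
direct antilinear analogue.
\end{example}

\smallskip

Denote by $\mathcal O$ the set of power series with a positive radius of
convergence. A series is called real if its coefficients are real, and
$\bar f$ is obtained from $f$ by conjugating the coefficients. Equip
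$\mathcal O$ with the product
$$\Big(\sum_j\alpha_jz^j\Big)*\Big(\sum_k\beta_kz^k\Big)
=\sum_{j,k}\alpha_j\,\tau^j(\beta_k)\,z^{j+k},$$
which corresponds to the product of biradial functions in \cite{HP}. This
makes $\mathcal O$ an associative real algebra without zero divisors, in
which the real even series are central.

Let $A$ be antilinear and quasinilpotent. Then $f(A)=\sum_j\alpha_jA^j$
converges in norm and $(f*h)(A)=f(A)h(A)$. If $h(0)\neq0$, then $h(A)$ is
invertible. Indeed, $h(A)=h(0)(I-k(A)A)$ for some $k\in\mathcal O$. Since
$Ak(A)=\bar k(A)A$, we have $\norm{(k(A)A)^n}\le M^n\norm{A^n}$ for a
constant $M$, so the Neumann series converges.

We say that $\Im\hat f$ changes sign at the origin if it takes both positive
and negative values in every neighbourhood of the origin. This condition
decides to which of two commutative subalgebras $f$ can be conjugated.

\begin{proposition}\label{normal}
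For every $f\in\mathcal O$ there are $g,h\in\mathcal O$ with $h(0)\ne0$ and
$f*h=h*g$ such that the following holds. If $\Im\hat f$ changes sign at the
origin, then $g$ is real and not even. Otherwise $g$ is even.
\end{proposition}

\begin{proof}
Write $f=u_1+iu_2+vz$ with $u_1,u_2,v$ even and $u_1,u_2$ real. On the
circle $|\lambda|=r$, the range of $\Im\hat f$ is the interval with centre
$u_2(r)$ and radius $r|v(r)|$. So $\Im\hat f$ changes sign at the origin if
and only if $v\neq0$ and $v$ vanishes to a lower order than $u_2$.

Suppose this is the case. Write $v=z^{2a}v_0$ and $u_2=z^{2a+2}u_0$ with
$v_0(0)\ne0$. Then $f=u_1+z^{2a}n$, where $n=v_0z+iu_0z^2$, and
$$n*n=z^2w^2,\qquad w^2=v_0\bar v_0-z^2u_0^2 .$$
Here $w$ is real and even, and we choose its sign so that
$v_0(0)+w(0)\ne0$. Put $h=v_0+w+iu_0z$, so that $h*z=n+wz$. We have
$n*(n+wz)=(n+wz)*(wz)$. Cancelling $z$ on the right gives $n*h=h*(wz)$.
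Thus $g=u_1+z^{2a+1}w$ will do.

In the remaining case we may assume $v\ne0$, for otherwise $f$ is even.
Write $u_2=z^{2b}u_0$ and $v=z^{2b}v_0$ with $u_0(0)\ne0$. Then
$f=u_1+z^{2b}n$, where $n=iu_0+v_0z$, and
$$n*n=-w^2,\qquad w^2=u_0^2-z^2v_0\bar v_0 .$$
Again $w$ is real and even, and we take $w(0)=u_0(0)$. With $h=n+iw$ we have
$h(0)\ne0$ and $n*h=h*(iw)$. Thus $g=u_1+iz^{2b}w$ will do.
\end{proof}

Consequently, if $\Im\hat f$ does not change sign, then $f(A)$ is similar to
a complex linear operator for every quasinilpotent antilinear $A$. Our main
result says that invariant subspaces can be present for exactly these
functions. Its proof is completed in Section \ref{sec4}.

\begin{theorem}\label{main}
On a separable infinite dimensional complex Hilbert space there exists a
quasinilpotent antilinear operator $A$ such that, for every
$f\in\mathcal O$,
\begin{enumerate}
\item[(i)] $f(A)$ is $\R$-transitive if and only if $\Im\hat f$ changes sign
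at the origin;
\item[(ii)] $f(A)$ is $\C$-transitive if and only if $f$ is not even.
\end{enumerate}
In particular, $A$ has no nontrivial invariant real subspace.
\end{theorem}

\smallskip

\begin{example}
For this $A$, all the odd powers are $\R$-transitive, and so are $A+iA^2$
and $A^2+A^3$. The operators $iI+A$ and $iA^2+A^3$ have nontrivial invariant
real subspaces but no complex ones. The even powers have both.
\end{example}

\smallskip

Theorem \ref{main} is deduced from the following complex linear result.

\begin{theorem}\label{linear}
Let $q\ge1$ be an integer and $\kappa=e^{2\pi i/q}$. On a separable infinite
dimensional complex Hilbert space there exist a complex linear
quasinilpotent operator $T$ and a unitary $\Gamma$ with $\Gamma^q=I$ and
$\Gamma T=\kappa T\Gamma$ such that the following holds for every
nonconstant $g\in\mathcal O$.
\begin{enumerate}
\item[(i)] If $g(\omega z)\equiv g(z)$ for some $\omega\ne1$ with
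$\omega^q=1$, then $g(T)$ has a nontrivial reducing subspace.
\item[(ii)] Otherwise $g(T)$ is $\C$-transitive. If, in addition, $g$ is
real, then $g(T)$ is $\R$-transitive.
\end{enumerate}
\end{theorem}

This settles the question of Halmos for any polynomial in place of the
square.

\begin{corollary}
For every polynomial $p$ of degree at least two there is a $\C$-transitive
complex linear Hilbert space operator $S$ such that $p(S)$ has a nontrivial
reducing subspace.
\end{corollary}

\begin{proof}
Take $z_0$ with $p'(z_0)=0$. There are $q\ge2$ and $g\in\mathcal O$ with
$g(0)=z_0$, $g'(0)\neq0$ and $p(g(z))=p(z_0)+z^q$. Put $S=g(T)$ and apply
Theorem \ref{linear}.
\end{proof}

For $q=2$, consecutive members of the chain $T,T^2,\Gamma,P$ commute, where
$P$ is the orthogonal projection onto an eigenvector of $\Gamma$. Hence
Lomonosov's theorem does not extend to chains of four operators on Hilbert
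space. On $\ell^1$ this was shown in \cite{Tr}.

\section{Graded operators without invariant subspaces}\label{sec3}
Here we run the construction of \cite{Cl,CCFH} so that it respects a
grading. In this section all operators are complex linear. Fix $q$ and
$\kappa$ as in Theorem \ref{linear}, and set
$$\theta_-=e^{i},\qquad\theta_+=e^{2i}.$$
No quotient of two of the four numbers $\theta_\pm,\bar\theta_\pm$ is a root
of unity. This will be used in Section \ref{sec4}.

\subsection{Graded blocks on finite dimensional spaces}

\begin{definition}
A block consists of a Hilbert space $K$ of finite dimension
$d\equiv1\pmod q$, a unitary $\Gamma$ on $K$ with $\Gamma^q=I$, and a
nilpotent contraction $t$ on $K$ with $\Gamma t=\kappa t\Gamma$. It is
required that $t$ has a cyclic vector $e$ with $\Gamma e=e$.
\end{definition}

For example, $K=\C$ with $\Gamma=1$ and $t=0$ is a block. Denote by
$\mathcal I(t)$ the closed unit ball of $t^2\C[t]$ in the operator norm.
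Every $U\in\mathcal I(t)$ is uniquely of the form $U=t^2p_U(t)$ with
$\deg p_U\le d-3$, where $p_U=0$ if $d\le2$. The coefficients of $p_U$ are
bounded uniformly in $U$.

Write a vector of $K^D$ as $v=(v_0,\ldots,v_{D-1})$, and let $[b]_j$ be the
vector with $b$ in the $j$th place and zeros elsewhere. Let $E_-$ and $E_+$
be the orthogonal projections onto the first and the last summand, and put
$$x=t\oplus\cdots\oplus t,\qquad \Theta=\theta_-E_-+\theta_+E_+,\qquad
(\tilde\Gamma v)_j=\kappa^j\Gamma v_j .$$

\begin{lemma}\label{step}
For every block $(K,\Gamma,t)$ there is a constant $C(t)$ such that
\begin{equation}\label{lip}
\norm{X^2p_U(X)-Y^2p_U(Y)}\le C(t)\norm{X-Y}
\end{equation}
for all $U\in\mathcal I(t)$ and all contractions $X,Y$ on a Hilbert space,
and such that the following holds. Let $0<\delta\le1-\norm t$, and let $M$
be a positive integer coprime to $q$. Then there are a multiple $D\ge3$ of
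$M$ with $D\equiv1\pmod q$, a block $(K^D,\tilde\Gamma,s)$ and numbers
$\varepsilon,\mu>0$ with these properties.
\begin{enumerate}
\item[(a)] $\norm{s-x}\le\delta$ and
$\norm{\varepsilon^{-1}s^d-x\Theta}\le2\delta$.
\item[(b)] For any $U_-,U_+\in\mathcal I(t)$ there is $G\in\mathcal I(s)$
with
$$\norm{G-U_-\oplus0\oplus\cdots\oplus0\oplus U_+}\le C(t)\delta .$$
\item[(c)] If $\norm v,\norm w\le2$ and $\norm{v_0},\norm{w_{D-1}}\ge1/4$,
then $\Re(Uv,w)\ge\mu$ for some $U\in\mathcal I(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The estimate \eqref{lip} follows from the bound on the coefficients of $p_U$
and from $\norm{X^k-Y^k}\le k\norm{X-Y}$.

We first find $u_0=\theta_-$, $u_{D-1}=\theta_+$ and $u_1,\ldots,u_{D-2}$ of
modulus at most $\delta$ such that
\begin{equation}\label{sums}
\sum_{j=0}^{D-1}u_j^k=0\qquad(k=1,\ldots,d-1).
\end{equation}
Start with the list $\theta_-,\theta_+$. For $k=1,\ldots,d-1$ in turn, if
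the $k$th power sum $\sigma$ of the current list is nonzero, adjoin $m$
copies of each $k$th root of $-\sigma/(km)$. This cancels $\sigma$ and
leaves the lower power sums unchanged. The new entries have modulus at most
$\delta$ if $m$ is large. Finally adjoin zeros until the length $D$
satisfies $D\geq 2d+1$, $M\mid D$ and $D\equiv1\pmod q$.

Define $(yv)_j=u_jtv_j+\delta v_{j-1}$, where $v_{-1}=0$. Then $xy=yx$,
$\norm y\le1$ and $\norm{y-x\Theta}\le2\delta$. Also
$\tilde\Gamma x=\kappa x\tilde\Gamma$ and
$\tilde\Gamma y=\kappa y\tilde\Gamma$. The operator $y-u_jx$ maps vectors
supported in the places $\ge j$ to vectors supported in the places
$\ge j+1$. Hence $\prod_j(y-u_jx)=0$. By \eqref{sums} and Newton's
identities, the elementary symmetric functions of the $u_j$ of orders
$1,\ldots,d-1$ vanish. As $x^d=0$, this product equals $y^D$. Thus $y^D=0$.

For $0\le k<d$ and $0\le j\le D$ put $b_{kj}=x^ky^j[e]_0$, so that
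$b_{kD}=0$. For $j<D$, the vector $b_{kj}$ is supported in the places
$\le j$, and its $j$th entry is $\delta^jt^ke$. These vectors therefore form
a basis of $K^D$. Define
$$Rb_{d-1,j}=b_{0,j+1},\qquad Rb_{kj}=0\quad(k<d-1).$$
Since $\tilde\Gamma b_{kj}=\kappa^{k+j}b_{kj}$ and $d\equiv1\pmod q$, we
have $\tilde\Gamma R=\kappa R\tilde\Gamma$. Put
$\varepsilon=\delta/(1+\norm R)$ and $s=x+\varepsilon R$. Then
$$s^{k+dj}b_{00}=\varepsilon^jb_{kj},\qquad s^d=\varepsilon y .$$
So $s$ is a nilpotent contraction with the cyclic vector $b_{00}$. It
defines a block, and (a) holds.

For (b), set
$$W_\pm=\frac{y(y-\theta_\mp s)}{\theta_\pm(\theta_\pm-\theta_\mp)}
\in s^2\C[s].$$
Replacing $y$ by $x\Theta$ and $s$ by $x$ turns $W_\pm$ into $x^2E_\pm$. By
(a), $\norm{W_\pm-x^2E_\pm}$ is thus at most an absolute constant times
$\delta$. Consequently $G_0=p_{U_-}(s)W_-+p_{U_+}(s)W_+$ differs from
$U_-\oplus0\oplus\cdots\oplus0\oplus U_+$ by at most $C'\delta$, where $C'$
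depends only on $t$. Take $G=G_0/(1+C'\delta)$ and $C(t)\ge2C'$.

For (c), observe that $E_-y=\theta_-xE_-$ and $yE_+=\theta_+xE_+$. Since
$s^{d^2}=\varepsilon^dy^d$, we get $E_-s^{d^2}=0$ and $s^{d^2}E_+=0$. If
$v_0\neq0$, then $v\notin\ran s^{d^2}$. So $v=s^kp(s)b_{00}$ for some
$k<d^2$ and a polynomial $p$ with $p(0)\ne0$. Because $k+2\le dD-d^2$,
$$s^2\C[s]v=\ran s^{k+2}\supset\ran s^{dD-d^2}=\ker s^{d^2}\ni E_+w .$$
If also $w_{D-1}\ne0$, then $(E_+w,w)>0$, and therefore
$\max_{2\le l<dD}|(s^lv,w)|>0$. Let $\mu$ be the minimum of this continuous
function on the compact set of pairs in (c). For $U$ take a unimodular
multiple of a suitable $s^l$.
\end{proof}

\subsection{The limit operator on an infinite dimensional space}
\label{limit}
Take any block $(K_0,\Gamma_0,t_0)$ with $\norm{t_0}\le1/2$. We apply Lemma
\ref{step} repeatedly to obtain blocks $(K_n,\Gamma_n,t_n)$ of dimensions
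$d_n$. The data of the step from $K_{n-1}$ to $K_n$ are denoted by
$\delta_n,D_n,\varepsilon_n,\mu_n,\Theta_n$. In this step $M$ is the product
of the primes $p\le n$ not dividing $q$. Thus
\begin{equation}\label{primes}
p\mid d_n\quad\text{for every prime }p\le n\text{ with }p\nmid q .
\end{equation}
The number $\delta_1\in(0,1/4]$ is arbitrary. For $n\ge1$ choose
$\delta_{n+1}>0$ so small that
\begin{gather}
\delta_{n+1}\le\min\Big\{\frac{\delta_n}{2},\ e^{-d_n^2},\
\frac{\varepsilon_n\delta_n}{2d_{n-1}}\Big\},\label{small1}\\
C(t_n)\delta_{n+1}\le2^{-n-2}\min\{1,\mu_1,\ldots,\mu_n\}.\label{small2}
\end{gather}
Since $\sum\delta_n\le1/2$, the lemma is applicable at every step.

Identify $b\in K_{n-1}$ with $([b]_0+[b]_{D_n-1})/\sqrt2\in K_n$. Let $H$ be
the completion of $\bigcup K_n$, and let $P_n$ be the orthogonal projection
onto $K_n$. An operator $U$ on $K_n$ extends to $K_m$, for $m>n$, as a
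direct sum of copies of $U$. These extensions are consistent and define an
operator $U^\sharp$ on $H$. The map $U\mapsto U^\sharp$ is an isometric
homomorphism, and $U^\sharp$ commutes with $P_m$ for $m\ge n$.

Because $D_n\equiv1\pmod q$, the operator $\Gamma_n$ agrees with
$\Gamma_{n-1}$ on $K_{n-1}$. The $\Gamma_n$ therefore define a unitary
$\Gamma$ on $H$ with $\Gamma^q=I$ and
$\Gamma t_n^\sharp=\kappa t_n^\sharp\Gamma$. The norm limit
$T=\lim t_n^\sharp$ exists and is a contraction. It satisfies
\begin{equation}\label{close}
\norm{T-t_n^\sharp}\le2\delta_{n+1},\qquad\Gamma T=\kappa T\Gamma .
\end{equation}
As $\norm{T^{d_n}}\le2d_n\delta_{n+1}\le2d_ne^{-d_n^2}$ for $n\geq1$, the
operator $T$ is quasinilpotent.

\begin{proposition}\label{trans}
The operator $T$ is $\C$-transitive.
\end{proposition}

\begin{proof}
Given unit vectors $\xi,\eta\in H$, we find a polynomial $p$ with
$(p(T)\xi,\eta)\ne0$. Choose $n\ge1$ such that $\norm{\xi-P_{n-1}\xi}$ and
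$\norm{\eta-P_{n-1}\eta}$ are at most $1/8$.

For $m>n$, the space $K_m$ is a direct sum of copies of $K_n$ indexed by
tuples $(j_{n+1},\ldots,j_m)$. Let $\Omega$ be the set of those $2^{m-n}$
tuples for which $j_l\in\{0,D_l-1\}$ for every $l$. For $\omega\in\Omega$,
let $\xi_\omega\in K_n$ be $2^{(m-n)/2}$ times the entry of $P_m\xi$ at
$\omega$. Define $\eta_\omega$ in the same way. The entry of $P_{n-1}\xi$ at
each $\omega\in\Omega$ is $2^{-(m-n)/2}P_{n-1}\xi$. Hence
$$2^{n-m}\sum_{\omega\in\Omega}\norm{\xi_\omega-P_{n-1}\xi}^2
\le\norm{P_m\xi-P_{n-1}\xi}^2\le\frac1{64},$$
and likewise for $\eta$. For at least half of the $\omega\in\Omega$ we thus
have both $\norm{\xi_\omega-P_{n-1}\xi}\le1/4$ and
$\norm{\eta_\omega-P_{n-1}\eta}\le1/4$.

In $K_n=K_{n-1}^{D_n}$, the first and the last entry of $P_{n-1}\xi$ and of
$P_{n-1}\eta$ have norm at least $7/(8\sqrt2)>1/2$. So for these $\omega$,
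Lemma \ref{step}(c) gives $U_\omega\in\mathcal I(t_n)$ with
$\Re(U_\omega\xi_\omega,\eta_\omega)\ge\mu_n$. Put $U_\omega=0$ for all
other tuples, and let $U=\bigoplus_\omega U_\omega$ on $K_m$. Then
$$\Re(UP_m\xi,P_m\eta)\ge\mu_n/2 .$$

Any direct sum of elements of $\mathcal I(t_n)$ which vanishes off $\Omega$
lies within $\sum_{l=n}^{m-1}C(t_l)\delta_{l+1}$ of $\mathcal I(t_m)$. This
follows by induction on $m$: approximate the two parts with $j_m=0$ and
$j_m=D_m-1$ by elements of $\mathcal I(t_{m-1})$, and apply Lemma
\ref{step}(b). By \eqref{small2}, there is thus $G\in\mathcal I(t_m)$ with
$\norm{G-U}\le\mu_n/4$.

Put $p(z)=z^2p_G(z)$. By \eqref{lip}, \eqref{small2} and \eqref{close}, we
have $\norm{p(T)-G^\sharp}\le2^{-m-1}$. Since $G^\sharp$ is a contraction
commuting with $P_m$,
$$\Re(p(T)\xi,\eta)\ge\frac{\mu_n}4
-\norm{\xi-P_m\xi}\,\norm{\eta-P_m\eta}-2^{-m-1}.$$
This is positive for large $m$.
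\end{proof}

As $H$ is infinite dimensional, it follows that $T$ is nonzero and
injective.

\section{Functions of the limit operator and an interpolation problem}
\label{sec4}
Suppose $g$ vanishes to order $\nu\geq2$ at the origin. On a block, the
polynomials in $g(t_n)$ then fill only about a fraction $1/\nu$ of the
algebra generated by $t_n$. The missing elements can be recovered one level
higher. By Lemma \ref{step}(a), a high power of $g(t_{n+1})$, suitably
normalized, acts on the two end summands like a new function of $t_n$. The
next lemma shows that this function and $g$ generate all high powers of $z$.
What matters is that the constants do not depend on $d$.

\begin{lemma}\label{interp}
Let $g\in\mathcal O$ vanish to order $\nu\ge1$ at the origin. There are
constants $c$ and $C\geq1$, depending only on $g$, with the following
property. Let $d\ge2$ be an integer such that
\begin{equation}\label{nosym}
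g(\omega z)\not\equiv g(z)\quad\text{whenever }\omega^{d-1}=1,\ \omega\ne1 .
\end{equation}
Put $m=\lceil d/\nu\rceil$ and $Y(z)=z^{1-d}g(z)^m$. Then for every integer
$j\ge c$ and every $\alpha\in\C$ with $|\alpha|=1$ there are
$a_1,\ldots,a_{4\nu}\in\mathcal O$ such that
\begin{equation}\label{ident}
\sum_{k=1}^{4\nu}\theta_\pm^k\,a_k(g(z))\,Y(z)^k=\alpha z^j
\end{equation}
for both signs. The functions $F_k(z)=a_k(g(z))(Y(z)/z)^k$ are analytic and
bounded by $C$ on the closed disc $|z|\le1/(Cd)$. If $g$ is real, the $a_k$
can be taken real.
\end{lemma}

\begin{proof}
All constants below depend only on $g$. Choose a local coordinate $\zeta$
with $g=\zeta^\nu$, and write
$$z=z(\zeta)=\beta\zeta e^{\ell(\zeta)},\qquad\beta\neq0,\quad\ell(0)=0 .$$
Put $N=d-1$ and $r=\nu m-N$, so that $1\le r\le\nu$. As a function of
$\zeta$,
$$Y=\beta^{-N}\zeta^re^{-N\ell(\zeta)} .$$
Let $\theta$ run through the four numbers $\theta_\pm,\bar\theta_\pm$, and
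let $\omega$ run through the $\nu$th roots of unity. Then
$$\theta\,Y(z(\omega\zeta))=\beta^{-N}\zeta^rZ_{\theta,\omega}(\zeta),
\qquad Z_{\theta,\omega}(\zeta)=\theta\omega^re^{-N\ell(\omega\zeta)} .$$

Choose an integer $l\geq1$ exceeding the order of vanishing of each of the
functions $\ell(\omega\zeta)-\ell(\omega'\zeta)$ that is not identically
zero. We claim that there are $\rho,c_0>0$ such that, for
$|\zeta|\le\rho/d$ and $(\theta,\omega)\ne(\theta',\omega')$,
\begin{equation}\label{sep}
\tfrac12\le|Z_{\theta,\omega}|\le2,\qquad
|Z_{\theta,\omega}-Z_{\theta',\omega'}|\ge c_0|\zeta|^l .
\end{equation}
By taking $\rho$ small, $|d\,\ell(\omega\zeta)|$ is made as small as we wish
on this disc, uniformly in $d$. This gives the first estimate. It also gives
the second one when $\theta\omega^r\ne\theta'\omega'^r$, since these numbers
belong to a fixed finite set.

Suppose then that $\theta\omega^r=\theta'\omega'^r$. The quotient
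$\theta/\theta'$ is a root of unity, so $\theta=\theta'$. Hence
$\omega_1=\omega'/\omega\neq1$ satisfies $\omega_1^r=1$, that is,
$\omega_1^N=1$. If $\ell(\omega_1\zeta)\equiv\ell(\zeta)$, then
$z(\omega_1\zeta)=\omega_1z(\zeta)$, and so $g(\omega_1z)\equiv g(z)$. This
is excluded by \eqref{nosym}. For small $\rho$ we therefore have
$$|Z_{\theta,\omega}-Z_{\theta,\omega'}|
\ge\tfrac12N|\ell(\omega\zeta)-\ell(\omega'\zeta)|\ge\tfrac12|\zeta|^l,$$
which proves \eqref{sep}.

Set $\alpha_\theta=\alpha$ for $\theta=\theta_\pm$ and
$\alpha_\theta=\bar\alpha$ for $\theta=\bar\theta_\pm$. For
$0<|\zeta|\le\rho/d$, consider the $4\nu$ linear equations
\begin{equation}\label{system}
\sum_{k=1}^{4\nu}b_k(\zeta)\big(\theta\,Y(z(\omega\zeta))\big)^k
=\alpha_\theta\,z(\omega\zeta)^j .
\end{equation}
By \eqref{sep}, the nodes are distinct and nonzero. So there is a unique
solution, and it is analytic in $\zeta$. Applying Lagrange's formula with
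the nodes $Z_{\theta,\omega}$ gives
$$|b_k(\zeta)|\le C_1|\beta|^{Nk}|\zeta|^{-rk}\,|\zeta|^{-4\nu l}
\max_\omega|z(\omega\zeta)|^j .$$
Take $c=4\nu(\nu+l)$. We may assume
$|z(\omega\zeta)|\le\min\{1,2|\beta\zeta|\}$ on the disc. Since
$rk\le4\nu^2$ and $j\geq c$, we obtain $|b_k|\le C_2|\beta|^{Nk}$. In
particular, $b_k$ is analytic at the origin.

Multiplying $\zeta$ by a $\nu$th root of unity only permutes the equations
\eqref{system}. By uniqueness, $b_k(\zeta)=a_k(\zeta^\nu)=a_k(g)$ for some
$a_k\in\mathcal O$. The equations with $\omega=1$ contain \eqref{ident}.
Moreover,
$$|Y/z|=|\beta|^{-d}|\zeta|^{r-1}|e^{-d\ell(\zeta)}|\le C_3|\beta|^{-N}.$$
The powers of $|\beta|^N$ thus cancel in $F_k=b_k(Y/z)^k$, and $F_k$ is
bounded by a constant on $|\zeta|\le\rho/d$. This region contains a disc
$|z|\le1/(Cd)$ in its interior.

Finally, let $g$ be real, so that $Y$ is real as a series in $z$. The four
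equations with $\omega=1$ are identities between series in $z$. Conjugating
the coefficients shows that the $\bar a_k$ satisfy them as well. Replacing
$\zeta$ by $\omega\zeta$ recovers all of \eqref{system}, so $\bar a_k=a_k$
by uniqueness.
\end{proof}

\begin{proposition}\label{ideal}
Let $T$ be as in Section \ref{limit}. Let $g\in\mathcal O$ be nonconstant,
with $g(\omega z)\not\equiv g(z)$ for every $\omega\neq1$ satisfying
$\omega^q=1$. Let $\mathcal W$ be the strong closure of the polynomials in
$g(T)$, with real coefficients if $g$ is real and with complex coefficients
otherwise. Then there is $c$ such that $\alpha T^j\in\mathcal W$ for all
$j\ge c$ and $\alpha\in\C$.
\end{proposition}

\begin{proof}
We may assume $g(0)=0$ and $|\alpha|=1$. Let $\nu$ be the order of $g$ at
the origin. For $n\ge\nu$, condition \eqref{nosym} holds with $d=d_n$.
Indeed, if it failed, it would fail for some $\omega$ of prime order $p$.
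Then $p\mid\nu$ and $p\mid d_n-1$. By \eqref{primes} this forces $p\mid q$,
contrary to the assumption on $g$.

Fix $j\ge c$, and apply Lemma \ref{interp} with $d=d_n$. Write
$\varepsilon=\varepsilon_{n+1}$ and define
$$G_n=\sum_{k=1}^{4\nu}\varepsilon^{-k}a_k(g(T))\,g(T)^{km}
=\sum_{k=1}^{4\nu}(\varepsilon^{-1}T^d)^kF_k(T).$$
Since $g(T)$ is quasinilpotent, the series $a_k(g(T))$ converge in norm.
Hence $G_n\in\mathcal W$.

We compare $G_n$ with the corresponding expression in $t_n^\sharp$. By
\eqref{close} and \eqref{small1},
$$\varepsilon^{-1}\norm{T^d-(t_{n+1}^\sharp)^d}
\le2d\,\varepsilon^{-1}\delta_{n+2}\le\delta_{n+1}.$$
Together with Lemma \ref{step}(a), this gives
\begin{equation}\label{est1}
\norm{\varepsilon^{-1}T^d-t_n^\sharp\Theta_{n+1}^\sharp}\le3\delta_{n+1}.
\end{equation}
As $t_n^\sharp$ is a contraction whose $d$th power vanishes, its resolvent
is bounded by $L_n=d(Cd)^d$ on the circle $|z|=1/(Cd)$. By \eqref{small1},
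$L_n^2\delta_{n+1}\to0$. For large $n$, the resolvents of $T$ and
$t_n^\sharp$ thus differ by at most $4L_n^2\delta_{n+1}$ on this circle.
Cauchy's formula yields
\begin{equation}\label{est2}
\norm{F_k(t_n^\sharp)}\le CL_n,\qquad
\norm{F_k(T)-F_k(t_n^\sharp)}\le4CL_n^2\delta_{n+1}.
\end{equation}
The number of terms in $G_n$ is independent of $n$. From \eqref{est1} and
\eqref{est2} we conclude that
$$\Big\Vert G_n-\sum_{k=1}^{4\nu}
(t_n^\sharp\Theta_{n+1}^\sharp)^kF_k(t_n^\sharp)\Big\Vert\to0 .$$

Let $E_{n+1}=E_-+E_+$ be the projection onto the two end summands of
$K_{n+1}$. We have $\Theta_{n+1}^k=\theta_-^kE_-+\theta_+^kE_+$, and these
projections commute with the copies of $t_n$. By \eqref{ident}, the last sum
therefore equals $\alpha(t_n^\sharp)^jE_{n+1}^\sharp$. The projection
$E_{n+1}^\sharp$ is the identity on $K_n$, so it tends strongly to $I$.
Hence $G_n\to\alpha T^j$ strongly.
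\end{proof}

The two theorems of Section \ref{sec2} now follow.

\begin{proof} {\it of Theorem \ref{linear}}.
If $g(\omega z)\equiv g(z)$ with $\omega=\kappa^a\ne1$, then $g(T)$ commutes
with the unitary $\Gamma^a$. This unitary is not scalar, since
$\Gamma^aT=\omega T\Gamma^a$ and $T\ne0$. Its eigenspaces reduce $g(T)$,
which proves (i).

In case (ii), let $V$ be a nonzero subspace invariant under $g(T)$. Here $V$
is complex, or merely real if $g$ is real. It is invariant under
$\mathcal W$. Take $\xi\in V$ with $\xi\neq0$. By Proposition \ref{ideal},
$V$ contains the complex span of the vectors $T^j\xi$ with $j\ge c$. Since
$T^c\xi\ne0$, this span is dense by Proposition \ref{trans}. So $V=H$.
\end{proof}

\begin{proof} {\it of Theorem \ref{main}}.
Take $q=2$ in Theorem \ref{linear}. Then $H=H_0\oplus H_1$, where $H_0$ and
$H_1$ are the eigenspaces of $\Gamma$. Both are nonzero, and $T$ maps each
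of them into the other. Let $\mathcal H=H_0\oplus\overline{H_1}$, the bar
denoting the conjugate Hilbert space. Thus $\mathcal H$ is the same real
Hilbert space as $H$, but its imaginary unit acts as $i\Gamma$. Let $A$ be
the map $T$ regarded as an operator on $\mathcal H$. Since $T$ anticommutes
with $i\Gamma$, the operator $A$ is antilinear. For real $g$ we have
$g(A)=g(T)$.

By Proposition \ref{normal}, $f(A)=h(A)g(A)h(A)^{-1}$. If $\Im\hat f$
changes sign at the origin, then $g$ is real and not even. So $g(A)=g(T)$ is
$\R$-transitive, and so is $f(A)$. Otherwise $g$ is even. Then $g(A)$ leaves
$H_0$ invariant, and $h(A)H_0$ is a nontrivial invariant real subspace of
$f(A)$. This proves (i).

If $f$ is even, the complex subspace $H_0$ reduces $f(A)$. Suppose $f$ is
not even, and let $V$ be a complex subspace invariant under $f(A)$. Then $V$
is invariant under the antilinear part
$\frac12(f(A)+if(A)i)=v(A^2)A$, where $v\ne0$. This operator is
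$\R$-transitive by (i), so $V$ is trivial.
\end{proof}

\section{Perturbations of self-adjoint antilinear operators}\label{sec5}
A real linear operator $B$ is self-adjoint if it is symmetric with respect
to the real part of the inner product. Its spectrum $\sigma(B)$ consists of
those $\lambda\in\C$ for which $\lambda I-B$ has no bounded inverse. For
antilinear $B$, we have $\lambda\in\sigma(B)$ if and only if
$|\lambda|^2\in\sigma(B^2)$ \cite{HR,HP}.

If $B$ is antilinear and self-adjoint, then $B=|B|\tau$, where
$|B|=(B^2)^{1/2}$ and $\tau$ is a conjugation commuting with $|B|$. (Take
the sign of $B$ on $(\ker B)^\perp$ and any conjugation on $\ker B$.) Such
an operator has many invariant subspaces. Whether they can all be destroyed
by a small perturbation depends only on the spectrum.

\begin{theorem}\label{approx}
Let $B$ be a self-adjoint antilinear operator on a separable infinite
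dimensional Hilbert space. Then $B$ is a norm limit of $\R$-transitive
antilinear operators if and only if
$\sigma(B)=\{\lambda:|\lambda|\le\norm B\}$. In this case the approximants
can be chosen to have all the properties in Theorem \ref{main}.
\end{theorem}

\begin{proof}
The properties in Theorem \ref{main} are preserved under multiplication by
positive numbers. This settles the case $B=0$, and we may assume
$\norm B=1$.

Suppose $\sigma(B)$ is not the closed unit disc. Then some $a\in[0,1)$ is
not in $\sigma(|B|)$. The complexification of $B$ has the spectrum
$\sigma(|B|)\cup-\sigma(|B|)$. The line $\Re z=a$ misses this set and
separates its points $1$ and $-1$. Hence, for every real linear operator
close enough to $B$, the Riesz projection belonging to $\Re z>a$ is
nontrivial. The half-plane is symmetric about the real axis, so this
projection is real and gives a nontrivial invariant real subspace.

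Suppose now that $\sigma(|B|)=[0,1]$, and let $0<\epsilon<1/4$. We choose
the first block as a graded variant of a matrix of Kahan \cite{Ka}. For odd
$d$, let $\C^d$ have the basis $e_0,\ldots,e_{d-1}$, and set
$$\Gamma_0e_j=(-1)^je_j,\qquad
Ne_j=\sum_{k>j,\ k-j\ \text{odd}}\frac{e_k}{k-j}.$$
Then $N$ is nilpotent, anticommutes with $\Gamma_0$ and has the cyclic
vector $e_0$. The matrix $N-N^*$ is a finite section of the Toeplitz matrix
with the symbol
$$2i\sum_{m>0,\ m\ \text{odd}}\frac{\sin m\varphi}{m}=\pm\frac{i\pi}2 .$$
So $\norm{\Im N}\le\pi/4$. Testing with a constant vector gives
$$\norm{\Re N}\ge\frac1d\sum_{0<m<d,\ m\ \text{odd}}\frac{d-m}m,$$
which tends to infinity with $d$. For large $d$, the matrices
$t=N/\norm{\Re N}$ and $S=\Re t$ thus satisfy $\norm S=1$ and
$\norm{t-S}\le\epsilon$. The spectrum of $S$ is symmetric and therefore
contains $\pm1$.

Every $a\in[-1,1]$ lies within $\epsilon$ of $\sigma(S)$. For otherwise no
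matrix on the segment from $S$ to $t$ has an eigenvalue on the line
$\Re z=a$. Then $t$ has eigenvalues on both sides of this line, although it
is nilpotent.

Carry out the construction of Section \ref{limit} with $q=2$, $t_0=t/3$ and
$\delta_1\le\epsilon/6$. Let $A$ be the resulting antilinear operator on
$\mathcal H$. The operator $S^\sharp$ anticommutes with $\Gamma$, so it is a
self-adjoint antilinear operator on $\mathcal H$. By \eqref{close},
$$\norm{3A-S^\sharp}\le2\epsilon .$$
The spectrum of $|S^\sharp|$ is a finite set $\Lambda$ which is
$\epsilon$-dense in $[0,1]$. Each of its points has infinite multiplicity.

Let $\psi:[0,1]\to\Lambda$ map each point to a nearest point of $\Lambda$,
and put $B'=\psi(|B|)\tau$. Then $\norm{B-B'}\le\epsilon$. Since
$\sigma(|B|)=[0,1]$, every point of $\Lambda$ is an eigenvalue of $|B'|$ of
infinite multiplicity. In each eigenspace of $|B'|$ and of $|S^\sharp|$,
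choose an orthonormal basis fixed by the respective conjugation. Matching
these bases gives a complex linear unitary $V$ with $B'=VS^\sharp V^*$.
Hence $\norm{B-V(3A)V^*}\le3\epsilon$.
\end{proof}

\smallskip

\begin{example}
The model for self-adjoint antilinear operators in \cite{HP} is the
multiplication operator $f\mapsto\lambda\overline{f(\lambda)}$ on $L^2$ of a
compactly supported biradial measure. Its square is multiplication by
$|\lambda|^2$. If the image of the measure under $\lambda\mapsto|\lambda|$
has the support $[0,1]$, then an arbitrarily small antilinear perturbation
removes all the nontrivial invariant real subspaces.
\end{example}

\smallskip

The perturbation in Theorem \ref{approx} cannot be compact. By a theorem of
Simoni\v c \cite{Si}, an operator $R$ on an infinite dimensional real
Hilbert space has a nontrivial invariant subspace whenever $R-R^*$ is
compact. Whether every compact antilinear perturbation of a self-adjoint
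antilinear operator has a nontrivial invariant \emph{complex} subspace is
not settled here.

\end{document}
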